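\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\be}{\mathbf e}
\newcommand{\bd}{\mathbf d}
\newcommand{\bk}{\mathbf k}
\newcommand{\bu}{\mathbf u}
\newcommand{\inn}{\mathrm{in}}
\DeclareMathOperator{\dv}{div}

\title[Vanishing viscosity limit to elastic vortex sheets]{Vanishing viscosity limit to compressible vortex sheets in three-dimensional elastodynamics}
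\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that smooth curved vortex sheets in three-dimensional compressible elastodynamics are limits of viscoelastic flows, provided the cones of shear waves on the two sides overlap. The viscosity is that of the Navier--Stokes equations, and the deformation gradient is not diffused. No analyticity, symmetry or smallness is assumed. For well-prepared data, the viscous solutions exist on a time interval independent of the viscosity and are described in $L^\infty$ by a nonlinear internal layer. They are stable with a constant that is polynomial in the Reynolds number.

The overlap condition is sharp. If the cones are disjoint, the standard planar layer amplifies perturbations by more than any power of the Reynolds number, in a time that tends to zero. This happens even for some sheets that have no inviscid growing mode. The main ingredient of the proof is an energy estimate, uniform in the viscosity, for the displacement of particles across a thin shear layer.
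\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A vortex sheet is a surface along which two inviscid flows slide past one another. Any amount of viscosity replaces it by a thin shear layer, and such layers are prone to the Kelvin--Helmholtz instability. Hence, once a sheet is known to be stable as a solution of a free boundary problem, one still has to ask whether it describes a slightly viscous flow.

We study this question for the compressible viscoelastic system in $\R^3$:
\begin{equation}\label{sys}
\begin{cases}
\p_t\rho+\dv(\rho v)=0,\\
\p_t(\rho v)+\dv(\rho v\otimes v)+\nabla p(\rho)=\dv(\rho FF^\top)+\ve\cL v,\\
\p_t(\rho F_j)+\p_k(\rho v_kF_j-\rho F_{kj}v)=0,\qquad \dv(\rho F_j)=0 .
\end{cases}
\end{equation}
Here $U=(\rho,v,F)$ consists of the density, the velocity and the deformation gradient, whose columns are $F_1,F_2,F_3$. The pressure is smooth, with $c^2:=p'(\rho)>0$, and
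\[
\cL=\mu\Delta+\nu\nabla\dv,\qquad \mu>0,\quad \nu\ge0 .
\]
The constraint $\dv(\rho F_j)=0$ is propagated by the flow. For $\ve=0$, \eqref{sys} is the system of isentropic elastodynamics.

\subsection{History Review}
For the Euler equations, Coulombel--Secchi \cite{CS} constructed supersonic vortex sheets in two dimensions, whereas planar sheets in three dimensions are always unstable. Elasticity creates a stable subsonic range. This was proved in two dimensions in \cite{CHW,CHWWY}, and for the three-dimensional linearized problem by Chen--Huang--Wang--Yuan \cite{CHWY1}. In \cite{CHWY2}, which is our starting point, the same authors constructed nonlinear three-dimensional sheets near planar states lying in a part of the linearly stable range.

The vanishing viscosity limit to shocks is well understood; see Goodman--Xin \cite{GX} in one dimension and Gu\`es--M\'etivier--Williams--Zumbrun \cite{GMWZ} for curved shocks. Much less is known for vortex sheets. The work on thin layers around general curved sheets is set in analytic spaces: see \cite{CaS} for viscous layers and \cite{CLS,EFM} for inviscid ones. Sueur \cite{Su} gave conditional convergence criteria, and Lu \cite{Lu} treated circularly symmetric compressible flows. Kang--Vasseur--Wang \cite{KVW} considered planar contact discontinuities without shear. Huang--Xin--Xu--Yuan \cite{HXXY} proved the large-time stability of planar viscous sheets at fixed viscosity.

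At a solid wall, a nondegenerate deformation gradient prevents strong boundary layers \cite{WX,GWX}. For a degenerate one, Li--Wang--Xie--Zhang \cite{LWXZ} recently proved the well-posedness of the two-dimensional incompressible boundary layer equations. In resistive MHD, Liu--Xie--Yang \cite{LXY} justified the Prandtl expansion when the tangential magnetic field does not vanish.

Our main result is a counterpart of \cite{GMWZ} for elastic vortex sheets. A smooth sheet is a vanishing viscosity limit whenever
\begin{equation}\label{intro}
|[v]\cdot\eta|<|(F^+)^\top\eta|+|(F^-)^\top\eta|\qquad\text{for all tangent vectors }\eta\ne0,
\end{equation}
uniformly on the sheet. We also show that the standard viscous layer is unstable when \eqref{intro} fails strictly.

\subsection{Main Challenges and Resolutions}
The layer has width $\sqrt\ve$, so the usual energy estimate grows like $e^{Ct/\sqrt\ve}$. We use as unknown the displacement $\xi$ of the particles from an approximate flow, following the linear theory of Frieman--Rotenberg \cite{FR}. The large shear then disappears from the inviscid terms. Each material surface in the layer carries a wave operator, and \eqref{intro} allows us to choose layers for which one slowly varying vector field $\cT$ is timelike for all these operators. The multiplier $\cT\xi$ is a second-order analogue of the secondary symmetrization of Trakhinin \cite{Tr}.

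Viscosity does not have a sign against this multiplier. It produces a term containing second derivatives of $\xi$, that is, first derivatives of the perturbation of $F$, and $F$ is not diffused. We remove this term exactly by using
\[
\cT\xi-\frac{\ve}{2\rho}\cL\xi .
\]
The added term is in the spirit of the effective velocities of Bresch--Desjardins \cite{BD} and Lin--Liu--Zhang \cite{LLZ}. With the coefficient $1/2$, the energy and the dissipation are both positive under the condition that $\cT$ be timelike, and nothing more is needed.

Section \ref{s2} contains the formulation and the results. The layer equations are solved in Section \ref{s3}, and approximate solutions of every order are built in Section \ref{s4}. Section \ref{s5} proves the uniform linear estimate, and Section \ref{s6} the convergence theorem. Section \ref{s7} treats disjoint cones.

\section{Formulation, Notations and Main Results}\label{s2}

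We write $\delta=\sqrt\ve$. A prime on a vector or matrix selects its first two rows, and $\nabla'=(\p_1,\p_2)$. The indices $a,b$ run over $1,2$, the indices $i,j$ run over $1,2,3$, and repeated indices are summed. The enthalpy $H$ is defined by $dH/d\rho=c^2/\rho$. We fix a smooth nondecreasing $\chi$ with $\chi(z)=0$ for $z\le0$ and $\chi(z)=1$ for $z\ge1$.

\subsection{Statement of the Vortex Sheet Problem}
We use coordinates $x=(y',\varphi(t,y))$ and set
\[
h=\p_3\varphi>0,\quad m=\rho h,\quad N=(-\nabla'\varphi,1),\quad \tau_a=e_a+\p_a\varphi\,e_3,\quad
\nabla^\varphi=(\nabla',0)+h^{-1}N\p_3 .
\]
As in \cite{CHWY2}, the surfaces $y_3=\text{const}$ move with the flow and the $F_j$ are tangent to them:
\begin{equation}\label{tan}
v_3=\p_t\varphi+v'\cdot\nabla'\varphi,\qquad F_{3j}=F_j'\cdot\nabla'\varphi .
\end{equation}
The material derivative and the derivative along $F_j$ are then
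\[
D=\p_t+v'\cdot\nabla',\qquad X_j=F_j'\cdot\nabla' ,
\]
and for smooth solutions \eqref{sys} becomes
\begin{gather}
\p_tm+\dv'(mv')=0,\qquad DF_j'=X_jv',\qquad \dv'(mF_j')=0,\label{kin}\\
Dv-X_jF_j+\nabla^\varphi H(\rho)=\ve\rho^{-1}\cL^\varphi v.\label{mom}
\end{gather}
Here $\cL^\varphi$ is $\cL$ with $\nabla$ replaced by $\nabla^\varphi$. The second equation in \eqref{kin} says that $[D,X_j]=0$, so it also gives $DF_{3j}=X_jv_3$.

Equations \eqref{kin} can be solved in terms of particle labels. Let $Y(t,\cdot,y_3)$ be diffeomorphisms of $\R^2$ and let $\dv'(m_0F'_{0j})=0$. Then
\begin{equation}\label{lab}
v'=-(\nabla'Y)^{-1}\p_tY,\qquad F'=(\nabla'Y)^{-1}F_0'(Y,y_3),\qquad m=m_0(Y,y_3)\det\nabla'Y
\end{equation}
solve \eqref{kin}. Every solution has this form, with $DY=0$ and $Y|_{t=0}=y'$.

Fix constant states $\bar U^\pm=(\bar\rho,\bar v^\pm,\bar F^\pm)$ such that $\bar v^\pm$ and $\bar F^\pm$ have zero third row and $\bar F^\pm$ have rank two. Put $\Omega_T^\pm=(0,T)\times\{\pm y_3>0\}$ and $[f]=(f^+-f^-)|_{y_3=0}$.

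\begin{definition}
A \emph{smooth vortex sheet} on $[0,T]$ is a solution $(U^\pm,\varphi^\pm)$ of \eqref{tan}--\eqref{mom} in $\Omega_T^\pm$ with $\ve=0$, such that
\[
[\varphi]=[\rho]=0,\qquad (U^\pm-\bar U^\pm,\varphi^\pm-y_3)\in H^\infty(\Omega_T^\pm),
\]
and $\rho$, $h$ and $F'F'^\top$ are uniformly positive. We denote by $U(t,x)$ the corresponding weak solution of \eqref{sys}, and by $\Gamma(t)=\{x_3=\varphi(t,x',0)\}$ its front.
\end{definition}

In these coordinates, the uniform version of \eqref{intro} is that for some $c_0>0$,
\begin{equation}\label{C}
|[v']\cdot\eta|\le|(F'^+)^\top\eta|+|(F'^-)^\top\eta|-c_0|\eta|\qquad\text{on }\{y_3=0\},\text{ for all }\eta\in\R^2 .
\end{equation}
It says that the two ellipses $v'^\pm+F'^\pm\mathbb B$ overlap, where $\mathbb B$ is the unit ball of $\R^3$. These ellipses are the sections of the cones of shear waves.

\subsection{The Viscous Layer}
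A \emph{planar layer} is a function $\bar U(t,z)=(\bar\rho,\bar v(t,z),\bar F(z))$ with zero third rows and limits $\bar U^\pm$ at $z=\pm\infty$, such that $\p_z\bar U(0,\cdot)$ is a Schwartz function and $\bar\rho\,\p_t\bar v=\mu\p_z^2\bar v$. Then $\bar U^\ve=\bar U(t,x_3/\delta)$ solves \eqref{sys}. We call the layer \emph{standard, of width $L$}, if
\[
\bar v(0,z)=\bar v^-+\kappa\,[\bar v],\qquad \bar F\bar F^\top=\bar F^-(\bar F^-)^\top+\kappa\,[\bar F\bar F^\top],\qquad \kappa=\tfrac12\big(1+\tanh(z/L)\big).
\]
Standard layers exist, by polar decomposition and the connectedness of the set of $2\times3$ matrices with orthonormal rows.

For a curved sheet, the layer unknowns $(m,v',F')$ depend on $(t,y',z)$. They solve \eqref{kin} together with
\begin{equation}\label{layer}
Dv'-X_jF_j'+(I+\nabla'\varphi\otimes\nabla'\varphi)^{-1}\big(Q\,\nabla'\varphi+\nabla'H(\rho)\big)=\mu\rho|N|^2(m^{-1}\p_z)^2v',
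\end{equation}
where $\varphi,\rho$ are the traces of the inviscid solution on $y_3=0$, and
\[
Q=\p_t^2\varphi+2v_a\p_t\p_a\varphi+(v_av_b-F_{aj}F_{bj})\p_a\p_b\varphi .
\]
Equation \eqref{layer} is derived in Section \ref{s4}. The traces of $(m,v',F')^\pm$ are solutions independent of $z$.

Let $\cS$ be the space of $f(t,y',z)$ with $z^nf\in H^\infty((0,T)\times\R^3)$ for all $n$. We say that $f$ \emph{matches} $f^\pm\in H^\infty(\Omega^\pm_T)$ if
\[
f-\chi(z)f^+(t,y',0)-(1-\chi(z))f^-(t,y',0)\in\cS .
\]

\begin{definition}
An \emph{admissible layer} is a solution $(m,v',F')^\inn$ of \eqref{kin} and \eqref{layer} with $\inf m^\inn>0$ and the following properties.
\begin{enumerate}
\item For some planar layer, $(m,v',F')^\inn-(\bar\rho,\bar v',\bar F')$ matches $(m,v',F')^\pm-(\bar\rho,\bar v'^\pm,\bar F'^\pm)$.
\item There are $c_1>0$ and $w(t,y')\in\R^2$, bounded with all its derivatives, such that
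\begin{equation}\label{g}
g:=F'F'^\top-(v'-w)\otimes(v'-w)\ge c_1I\qquad\text{for all }(t,y',z).
\end{equation}
\end{enumerate}
An \emph{admissible initial layer} satisfies the same conditions at $t=0$, with the equations replaced by $\dv'(mF_j')=0$. We write $U^\inn=(\rho|_{y_3=0},v^\inn,F^\inn)$, the third rows being given by \eqref{tan}.
\end{definition}

\subsection{Main Results and Discussion}

\begin{theorem}\label{T1}
{\rm(a)} A smooth vortex sheet that satisfies \eqref{C} at $t=0$ has admissible initial layers. Each of them evolves into an admissible layer on some interval $[0,T_1]$, $T_1>0$.

{\rm(b)} Let $\bar U^\pm$ satisfy \eqref{C} and let $T>0$. If $(U^\pm-\bar U^\pm,\varphi^\pm-y_3)$ is small enough in $H^{12}(\Omega_T^\pm)$, then the sheet has an admissible layer on all of $[0,T]$.
\end{theorem}

\begin{theorem}[Vanishing viscosity limit]\label{T2}
Consider a smooth vortex sheet with an admissible layer on $[0,T]$, and an integer $s\ge3$. For all small $\ve>0$ there is a solution $U^\ve\in\bar U^\ve+C([0,T];H^s(\R^3))$ of \eqref{sys} with the following properties. All constants are independent of $\ve$.

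{\rm(i)} For every $n$, on $[0,T]\times\R^3$,
\[
|\rho^\ve-\rho|\le C\sqrt\ve,\qquad |U^\ve-U|\le C\sqrt\ve+C_n\Big(1+\frac{\operatorname{dist}(x,\Gamma(t))}{\sqrt\ve}\Big)^{-n}.
\]
In particular, $U^\ve-U=O(\ve^{1/(2p)})$ in $L^\infty(0,T;L^p_{\rm loc})$ for $1\le p<\infty$.

{\rm(ii)} There are changes of variables $\varphi^\ve=\varphi^\pm+O(\sqrt\ve)$ such that, uniformly on $\Omega_T^\pm$,
\[
U^\ve(t,y',\varphi^\ve(t,y))=U^\pm(t,y)+U^\inn(t,y',y_3/\sqrt\ve)-U^\pm(t,y',0)+O(\sqrt\ve).
\]

{\rm(iii)} There is $M=M(s)$ with the following property. If $\tilde U_0$ satisfies the constraint in \eqref{sys} and $d:=\|\tilde U_0-U^\ve(0)\|_{H^s}\le\ve^{M+1}$, then the solution $\tilde U$ of \eqref{sys} with data $\tilde U_0$ exists on $[0,T]$, and
\[
\sup_{0\le t\le T}\|\tilde U(t)-U^\ve(t)\|_{H^{s-1}}\le\ve^{-M}d .
\]
If the sheet and the layer are planar, one can take $U^\ve=\bar U^\ve$.
\end{theorem}

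\begin{theorem}[Sharpness]\label{T3}
Suppose that $|[\bar v']\cdot\eta|>|(\bar F'^+)^\top\eta|+|(\bar F'^-)^\top\eta|$ for some $\eta$, and let $\bar U$ be a standard layer of any width. For all $s\ge3$ and $M>0$ there is $A>0$ with the following property. For every small $\ve$, system \eqref{sys} has solutions $\tilde U$, with $d=\|\tilde U(0)-\bar U^\ve(0)\|_{H^s}>0$ arbitrarily small, such that
\[
\|\tilde U(t_\ve)-\bar U^\ve(t_\ve)\|_{L^2}\ge\ve^{-M}d,\qquad t_\ve=A\sqrt\ve\,|\log\ve| .
\]
\end{theorem}

\begin{remark}
Under \eqref{C}, every standard layer is admissible for a positive time (Section \ref{s3}). Theorems \ref{T2}(iii) and \ref{T3} therefore decide its stability, except when the two ellipses are tangent.

The states of \cite{CHWY2} have $\bar v^\pm=\pm\bar v_1e_1$ and $\bar F^-=-\bar F^+$. If $\mathrm F_1,\mathrm F_2$ are the nonzero rows of $\bar F^+$, then \eqref{C} reads $\bar v_1^2<|\mathrm F_1\times\mathrm F_2|^2/|\mathrm F_2|^2$. The existence theorem of \cite{CHWY2} requires a quarter of this bound and one further inequality. For these states, \eqref{C} is also the inviscid threshold. For unequal stresses it can be strictly more restrictive; see Remark \ref{gap}.
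\end{remark}

\begin{remark}
As in \cite{GMWZ}, the inviscid solution is given and the viscous data are well prepared. They consist of an arbitrary admissible initial layer and corrections of size $\sqrt\ve$. We do not treat discontinuous viscous data.

We work in $H^\infty$ to avoid counting derivatives. For fixed $s$ the construction has finitely many steps, and each uses finitely many derivatives of the sheet. It therefore applies to sheets of sufficiently high finite regularity, such as those of \cite{CHWY2} with large Sobolev index.
\end{remark}

\subsection{Functional Spaces}
The following classes organize the matched asymptotic expansions. Let $\cA$ be the set of families
\[
f^\delta(t,y)=f(t,y,y_3/\delta,\delta),\qquad \delta>0\text{ small},
\]
where $f(t,y,z,\delta)$ is smooth on $[0,T]\times\R^3\times\R\times[0,1]$ and
\[
\sup_{t,z,\delta}\big(\|\p^\alpha f\|_{L^\infty_y}+|z|^n\|\p^\alpha\p_zf\|_{L^\infty_y}\big)<\infty\qquad\text{for all }\alpha,n.
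\]
Define $\cA_0$ in the same way with $L^2_y$ in place of $L^\infty_y$. Its elements are bounded in $L^\infty_tL^2_y$, since $|f|\le|f|_{z=0}|+\int|\p_zf|\,dz$. Let $\cA^1$ (resp.\ $\cA_0^1$) consist of the $f^\delta$ such that $f^\delta$ and $\p_3f^\delta$ lie in $\cA$ (resp.\ $\cA_0$). We drop the superscript $\delta$ when convenient.

The \emph{symbol} of $f^\delta\in\cA$ consists of its outer parts and its inner part:
\[
f^\pm(t,y)=\lim_{\delta\to0}f^\delta(t,y)\quad(\pm y_3>0),\qquad f^\inn(t,y',z)=\lim_{\delta\to0}f^\delta(t,y',\delta z).
\]
By the chain rule and Sobolev embedding, $\cA$ is an algebra closed under composition with smooth functions, and $\cA_0$ is an ideal. Both are stable under $\p_t$, $\nabla'$, $\delta\p_3$, and under the substitution $y'\mapsto Y$ when $Y-y'\in\cA$. The symbol respects these operations, with $\delta\p_3$ acting as $0$ on $f^\pm$ and as $\p_z$ on $f^\inn$. In particular, if $f\in\cA^1$, then $f^\inn$ is independent of $z$ and equals the common trace of $f^\pm$.

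\begin{lemma}\label{symb}
{\rm(i)} For $f\in\cA$ and $\pm y_3>0$,
\[
f^\delta=f^\pm(t,y)+f^\inn(t,y',y_3/\delta)-f^\pm(t,y',0)+O(\delta).
\]
If the symbol is uniformly positive, then so is $f^\delta$ for small $\delta$.

{\rm(ii)} If $f\in\cA_0$ has zero symbol, then $f\in\delta\cA_0$.

{\rm(iii)} If $f^\inn$ matches $f^\pm$, they form the symbol of some $f\in\cA_0$. This lifting can be chosen linear and commuting with $\p_t$ and $\nabla'$.

{\rm(iv)} If $f^\pm\in H^\infty(\Omega_T^\pm)$, $[f]=0$, and $G$ matches $\p_3f^\pm$, then some $f\in\cA_0^1$ has outer parts $f^\pm$ and $(\p_3f)^\inn=G$.
\end{lemma}

\begin{proof}
(i) For $\pm z\ge0$, replacing $y_3$ by $0$ in $f(t,y,z,0)-f(t,y,\pm\infty,0)$ costs $C|y_3|/(1+|z|)\le C\delta$. For the positivity, distinguish $|y_3|\le\sqrt\delta$ from $|y_3|\ge\sqrt\delta$.

(ii) By Taylor's formula we may assume that $f$ is independent of $\delta$. The families $\chi(\pm y_3/\delta)f(t,y,\pm\infty)$ vanish identically. After subtracting them, $f$ decays rapidly in $z$ and vanishes at $y_3=0$. Then $f^\delta=\delta(zf_1)^\delta$ with $f_1=\int_0^1\p_3f(t,y',\theta y_3,z)\,d\theta$.

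(iii) Extend $f^\pm$ across $y_3=0$ by Seeley's reflection, and put $f_*=\chi(z)f^++(1-\chi(z))f^-$. Take $f=f_*+\theta(y_3)(f^\inn-f_*^\inn)$, where $\theta\in C_c^\infty$ equals $1$ near $0$.

(iv) We have $f_*\in\cA_0^1$, because $\delta^{-1}\p_z\chi\,(f^+-f^-)=z\p_z\chi\,(f^+-f^-)/y_3$. The function $G_1=G-(\p_3f_*)^\inn$ lies in $\cS$. Take $f=f_*+\delta\theta(y_3)\int_0^zG_1$.
\end{proof}

\section{Well-posedness of the Layer Problem}\label{s3}

The operators $D$ and $X_j$ contain no $z$-derivative, so the layer equations lose no derivatives. The same mechanism is used at a wall in \cite{LWXZ}. By \eqref{kin}, the quantity $\vartheta=m\det(F'F'^\top)^{1/2}$ satisfies $D\vartheta=0$. Adjoin the labels by $DY=0$, $Y|_{t=0}=y'$, and set $W=(v',F',\vartheta,Y-y')$. The evolution equations of the layer take the form
\begin{equation}\label{W}
\p_tW+A_a(W)\p_aW+G(t,y',W)=\Pi\big\{\p_z(\beta\p_zv')-\tfrac12\p_z\beta\,\p_zv'\big\}.
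\end{equation}
The matrices $A_a$ are symmetric, $\Pi$ is the inclusion of the $v'$ components, and
\[
\beta=\mu\rho|N|^2\vartheta^{-2}\det(F'F'^\top).
\]
The constraint in \eqref{kin} is propagated, by \eqref{lab}.

\subsection{The Linear Problem}

\begin{lemma}\label{linlayer}
Suppose that the $A_a$ are symmetric, that $\inf\beta>0$, and that all coefficients in
\begin{equation}\label{V}
\p_tV+A_a\p_aV+C_0V=\Pi\big\{\p_z(\beta\p_z\Pi^\top V)+C_1\p_zV\big\}+r
\end{equation}
are bounded with all their derivatives. For $r$ and $V(0)$ in $H^\infty$ there is a unique solution in $H^\infty$. If $r,V(0)\in\cS$, then $V\in\cS$.
\end{lemma}

\begin{proof}
Apply $\p^\alpha_{y',z}$ with $|\alpha|\le n$ and multiply by $\p^\alpha V$. The terms in braces are paired only with $\Pi^\top\p^\alpha V$, and we integrate their top-order parts once by parts in $z$. This gives, for some $c_2>0$,
\begin{equation}\label{Vest}
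\frac d{dt}\|V\|_{H^n}^2+c_2\|\p_z\Pi^\top V\|_{H^n}^2\le C_n\|V\|_{H^n}^2+\|r\|_{H^n}^2 .
\end{equation}
The estimate is unchanged if a small positive multiple of $\Delta V$ is added to the right side of \eqref{V}. This yields existence, and the case $n=0$ yields uniqueness. Conjugation by $(1+z^2)^n$ preserves the form of \eqref{V}, so the last assertion follows from the first.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
\emph{Step 1: evolution.} Take an admissible initial layer. Modify $\beta$ outside a neighborhood of the closure of the initial range of $(F',\vartheta)$, so that it is smooth and uniformly positive. Let $\bar W$ correspond to the planar layer, whose labels are $\bar Y=y'-\int_0^t\bar v'$, and put
\[
W_*=\bar W+\chi\,(W^+-\bar W^+)|_{y_3=0}+(1-\chi)(W^--\bar W^-)|_{y_3=0}.
\]
The traces of $W^\pm$ solve \eqref{W}, and $\bar W$ solves \eqref{W} for the planar sheet. Hence the residual $r$ of $W_*$ lies in $\cS$.

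Let $V=W-W_*$, $\tilde v=\Pi^\top V$ and $\tilde\beta=\beta(W)-\beta(W_*)$. Subtract the two equations and perform the estimate of Lemma \ref{linlayer}. In the diffusion, derivatives of $V$ of order above $|\alpha|$ occur only in
\[
\p_z\p^\alpha(\beta\p_z\tilde v+\tilde\beta\p_zv_*'),\qquad \p_z\p^\alpha\tilde\beta\,\p_zv',\qquad \p_z\beta\,\p_z\p^\alpha\tilde v .
\]
Integrate the first two by parts in $z$. Apart from $-\int\beta|\p_z\p^\alpha\tilde v|^2$, Moser's inequalities bound all resulting terms by $C(\|V\|_{W^{2,\infty}})\|V\|_{H^n}(\|V\|_{H^n}+\|\p_z\tilde v\|_{H^n})$. Thus \eqref{Vest} holds with $C_n=C_n(\|V\|_{W^{2,\infty}})$.

With artificial viscosity, \eqref{W} is a parabolic system with diagonal principal part. The case $n=4$ of \eqref{Vest} gives a lifespan independent of the artificial viscosity, and all higher norms stay bounded on that interval. In the limit we obtain $V\in H^\infty$. By the mean value theorem $V$ solves a system of the form \eqref{V}, so $V\in\cS$. For a short time the modification of $\beta$ is not seen, and \eqref{g} persists with the initial $w$.

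\smallskip
\emph{Step 2: initial layers.} Work at $t=0$, $y_3=0$. By \eqref{C} and a comparison of support functions, $[v']\in\theta(F'^+\mathbb B+F'^-\mathbb B)$ for a constant $\theta<1$. So at each point there is a vector $w$ with $g^\pm\ge(1-\theta^2)F'^\pm(F'^\pm)^\top$. Since $g$ is concave in $w$, a partition of unity on a fine lattice gives a smooth $w(y')$ for which $g^\pm$ are uniformly positive.

Next we join $B^-=m^-F'^-$ to $B^+=m^+F'^+$ by a smooth path of matrix fields that have divergence-free columns, are uniformly of rank two, and are constant up to $H^\infty$. The fields $(-\p_2\psi,\p_1\psi)$ with $\psi\in C_c^\infty$ are dense among the divergence-free fields in $H^2(\R^2)$. Therefore a short segment joins $B^\pm$ to a field whose three stream functions form an immersion $\R^2\to\R^3$ that is linear outside a compact set.

By the Smale--Hirsch theorem \cite{Sm,Hi}, immersions of a disk in $\R^3$ that agree with a given linear map near the boundary are classified, up to regular homotopy fixed near the boundary, by $\pi_2(SO(3))=0$. Hence $B^\pm$ can be joined to constant matrices. The constant $2\times3$ matrices of rank two form a connected set, so the path exists. Write it as $B(y',z)$, with $B=B^-$ for $z\le0$ and $B=B^+$ for $z\ge1$, and set
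\[
(m,v')=\chi\,(m,v')^++(1-\chi)(m,v')^-,\qquad F'=\Theta(z)B/m .
\]
Choose $\Theta\ge1$ smooth, equal to $1$ for large $|z|$, and large on $[0,1]$. Then \eqref{g} holds for all $z$, which proves (a).

\smallskip
\emph{Step 3: sheets close to a plane.} Take a standard layer and a constant $w$ such that $\bar g^\pm>0$. By convexity, $\bar g(0,z)\ge\kappa\bar g^++(1-\kappa)\bar g^-$. Since $\bar v(t,z)-\bar v(0,z)=O(t/L^2)$, the planar layer is admissible for a positive time, and on $[0,T]$ if $L$ is large.

Define the initial layer by the formula for $W_*$, applied to the variables $(m,v',mF')$. It satisfies the constraint. The norms $\|V(0)\|_{H^4}$ and $\|r\|_{L^2H^4}$ tend to zero with the $H^{12}$ norm of the perturbation, while $C_4$ stays bounded. By \eqref{Vest}, $V$ exists and is small on $[0,T]$. This proves (b).\qed

\section{Approximate Solutions}\label{s4}

In Sections \ref{s4}--\ref{s6} we fix a sheet and an admissible layer on $[0,T]$. Replace $w$ by $\theta(y_3)w+(1-\theta(y_3))v'^\pm$, where $0\le\theta\le1$ has small support and equals $1$ near $0$. The new $w(t,y)$ is smooth across $y_3=0$, is independent of $\delta$, and makes $g$ uniformly positive in $\Omega_T^\pm$ as well. Set
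\[
\cT=\p_t+w\cdot\nabla',\qquad B=(v'-w)\cdot\nabla' .
\]
Then $D=\cT+B$, and
\begin{equation}\label{box}
D^2-X_jX_j=\cT^2+2B\cT-\p_a(g_{ab}\p_b\,\cdot\,)+\text{a combination of }\p_1,\p_2 .
\end{equation}
The coefficients of the last term involve only $(t,y')$-derivatives of $v',F',w$.

\begin{proposition}\label{app}
For every $k$ there are $\varphi^a\in y_3+\cA_0^1$ and $U^a\in\bar U(t,y_3/\delta)+\cA_0$ with the following properties. The outer parts of $\varphi^a$ are $\varphi^\pm$, the symbol of $U^a$ is $(U^\pm,U^\inn)$, and $\rho^a\in\cA^1$. The functions $\rho^a,h^a,g^a$ are uniformly positive. Equations \eqref{tan} and \eqref{kin} hold exactly, and \eqref{mom} holds up to an error $R^a\in\delta^k\cA_0$. Finally, \eqref{lab} holds with labels such that $Y-y'\in\cA$ and $\det\nabla'Y$ is uniformly positive.
\end{proposition}

Use Lemma \ref{symb}(iii) to lift the initial values of $m$ and $mF'$ to $m_0\in\bar\rho+\cA_0$ and $m_0F_0'\in\bar\rho\bar F'+\cA_0$. The constraint $\dv'(m_0F'_{0j})=0$ holds exactly. Our unknown is
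\[
\bu=(Y,\varphi,\rho)\in(\bar Y,y_3,\bar\rho)+\cA_0\times\cA_0^1\times\cA_0^1 ,
\]
with $\det\nabla'Y$, $h$ and $\rho$ uniformly positive. Define $m,v,F$ by \eqref{lab} and \eqref{tan}, and let $\cN(\bu)=(R_0,R)$, where
\[
R_0=\rho h-m,\qquad R=Dv-X_jF_j+\nabla^\varphi H(\rho)-\delta^2\rho^{-1}\cL^\varphi v .
\]
Modulo $\cA_0$, these expressions equal their values on the planar layer. Thus $\cN(\bu)\in\cA_0$. Its outer parts are the inviscid equations.

To compute the inner part, note that $v=\p_t\varphi\,e_3+v_a\tau_a$, and that $\varphi^\inn,\rho^\inn$ do not depend on $z$. Hence $N\cdot\p_zv^\inn=0$. Omitting the superscript on the right, we find
\begin{equation}\label{Rin}
R^\inn=\Big(Dv_a-X_jF_{aj}-\frac{\mu|N|^2}{\rho}(h^{-1}\p_z)^2v_a\Big)\tau_a+Qe_3+(\nabla'H,0)+\frac{c^2}{\rho h}(\p_3\rho)^\inn N .
\end{equation}
When $R_0^\inn=0$, the equations $\tau_a\cdot R^\inn=0$ are exactly \eqref{layer}. The equation $N\cdot R^\inn=0$ determines $(\p_3\rho)^\inn$ algebraically.

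\subsection{The Linearized Inviscid Problem}

\begin{lemma}\label{outer}
For arbitrary sources in $H^\infty(\Omega_T^\pm)$, the linearization of $\cN^\pm$ at the vortex sheet has a solution $(\dot Y,\dot\varphi,\dot\rho)\in H^\infty(\Omega_T^\pm)$ with $[\dot\varphi]=[\dot\rho]=0$.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction.} Put $\xi'=-(\nabla'Y)^{-1}\dot Y$, $\psi=(\xi',\dot\varphi)$, $q=c^2\dot\rho/\rho$ and $\xi=E\psi$, where $E$ has the columns $\tau_1,\tau_2,e_3$. The variation of a quantity $f$ at fixed label is $\dot f+\xi'\cdot\nabla'f$, and that of the position $x$ is $\xi$. In the coordinates $(t,Y,y_3)$ the operators $D,X_j$ do not vary, and $Dv-X_jF_j=(D^2-X_jX_j)x$. Moreover $\dot m=-\dv'(m\xi')$. Therefore
\begin{align*}
\dot R&=(D^2-X_jX_j)\xi-\xi'\cdot\nabla'(Dv-X_jF_j)+\nabla^\varphi q-h^{-1}\p_3H\,\nabla^\varphi\psi_3,\\
\rho^{-1}\dot R_0&=\p_3\psi_3+hc^{-2}q+\rho^{-1}\dv'(m\xi').
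\end{align*}
Eliminate $\p_3\psi_3$ from the first line by means of the second, multiply by $hE^\top$, and use \eqref{box}. With $\mathsf M=hE^\top E>0$, we have to solve
\begin{align}
\mathsf M(\cT^2+2B\cT-g_{ab}\p_a\p_b)\psi+(h\nabla'q,\p_3q)&=f+\ell(\psi,\cT\psi,\nabla'\psi,q),\label{o1}\\
hc^{-2}q+h\dv'\psi'+\p_3\psi_3&=f_0+\ell(\psi),\label{o2}
\end{align}
with $[\psi_3]=[q]=0$. Here $\ell$ denotes linear expressions whose coefficients are smooth on each side. Extend the coefficients to $t\ge-t_0$, with $t_0>0$ so small that positivity is kept. Extend the sources so that they vanish near $t=-t_0$.

\smallskip
\emph{Step 2: tangential regularity.} Introduce $\pi=\cT\psi$ and $\theta_a=\p_a\psi$ as new unknowns, and apply $\cT$ to \eqref{o2}. Since $[\p_3,\cT]=\p_3w\cdot\nabla'$, we obtain
\begin{align*}
\cT\psi=\pi,\qquad \cT\theta_a-\p_a\pi&=-(\p_aw_b)\theta_b,\\
\mathsf M(\cT\pi+2B\pi-g_{ab}\p_a\theta_b)+(h\nabla'q,\p_3q)&=f+\ell(\psi,\pi,\theta,q),\\
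hc^{-2}\cT q+h\dv'\pi'+\p_3\pi_3&=\cT f_0+\ell(\psi,\pi,\theta,q).
\end{align*}
After the equations for $\theta_a$ are multiplied by $g_{ab}\mathsf M$, this system is symmetric hyperbolic. We pose it on all of $\R^3$, with zero data at $t=-t_0$.

The coefficient of $\p_3$ is constant. The other coefficients jump at $y_3=0$, but all their $(t,y')$-derivatives are bounded. Thus the $L^2$ estimates for $(t,y')$-derivatives of every order close. They also hold uniformly when each $\p_i$ is replaced by a centered difference quotient, which turns the system into an ODE. In the limit we get a solution with all $(t,y')$-derivatives in $L^2$.

The equations give $\p_3q,\p_3\pi_3\in L^2$ across $y_3=0$, and $\cT\psi_3=\pi_3$ gives the same for $\p_3\psi_3$. Hence $[q]=[\psi_3]=0$. The identities $\theta_a=\p_a\psi$ and \eqref{o2} follow by integration along $\cT$.

\smallskip
\emph{Step 3: normal regularity.} Let $\mathcal H^n$ be the space of functions whose derivatives containing at most $n$ factors $\p_3$ are in $L^2$ on each side. Suppose that $(\psi,q)\in\mathcal H^n$. Then \eqref{o2} and the third row of \eqref{o1} give $(\psi_3,q)\in\mathcal H^{n+1}$. The first two rows of \eqref{o1} form a system of wave equations for $\psi'$ in $(t,y')$, with parameter $y_3$ and source in $\mathcal H^{n+1}$. So $\psi'\in\mathcal H^{n+1}$, and the lemma follows by induction.
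\end{proof}

\subsection{Proof of Proposition \ref{app}}
By Lemma \ref{symb}(iii)--(iv), choose $\bu$ with outer parts $(Y^\pm,\varphi^\pm,\rho^\pm)$, with inner labels $Y^\inn$, with $h^\inn=m^\inn/\rho$, and with $(\p_3\rho)^\inn$ given by $N\cdot R^\inn=0$. The last two functions satisfy the matching conditions because $h^\pm$ and $\p_3\rho^\pm$ obey the same algebraic relations. Then $\cN(\bu)$ has zero symbol, so it lies in $\delta\cA_0$.

Suppose that $\cN(\bu)=\delta^nS$ with $S\in\cA_0$ and $n\ge1$. For $\dot\bu\in\cA_0\times\cA_0^1\times\cA_0^1$, Taylor's formula gives
\[
\cN(\bu+\delta^n\dot\bu)\in\delta^n\big(S+d\cN(\bu)\dot\bu\big)+\delta^{2n}\cA_0 .
\]
By Lemma \ref{symb}(ii), we gain a factor $\delta$ if $S+d\cN(\bu)\dot\bu$ has zero symbol. Solve the outer equations by Lemma \ref{outer}, and lift the solution by Lemma \ref{symb}. This reduces the problem to the case $S^\pm=0$, in which $S^\inn\in\cS$.

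In that case we take $\dot\bu$ with zero outer parts. Then $\dot\varphi^\inn=\dot\rho^\inn=0$, while $\dot Y^\inn$, $\dot h^\inn$ and $(\p_3\dot\rho)^\inn$ can be prescribed freely in $\cS$. The equation for $R_0$ expresses $\dot h^\inn$ through $\dot m^\inn$ and the source. By \eqref{Rin}, the tangential equations become the linearization of \eqref{layer}, with a source in $\cS$.

The linearization of \eqref{W} has the form \eqref{V}. We solve it with zero initial data and with this source in the $v'$ components, and we let $\dot Y^\inn$ be the last component of the solution. The other components are the variations that $\dot Y^\inn$ induces through \eqref{lab}. For $\dot v'$ this is the linearization of $DY=0$. For $\dot F'$ and $\dot\vartheta$ it follows from uniqueness for their transport equations. Finally, the normal equation defines $(\p_3\dot\rho)^\inn\in\cS$.

By induction we reach $\cN(\bu)\in\delta^{k+1}\cA_0$, without changing the symbols of $\bu$, $h$ and $\p_3\rho$. Replace $\rho$ by $\rho^a=m/h$. This changes $\rho$ by an element of $\delta^{k+1}\cA_0$, and $R$ by an element of $\delta^k\cA_0$. The positivity statements follow from Lemma \ref{symb}(i).\qed

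\section{Variable Coefficient Linearized Problem}\label{s5}

We write $(\rho,v,F)$ for $U^a$. In this section and the next, all functions are regarded as functions of $(t,x)$, and $\p_i,\nabla$ are Cartesian derivatives. The vector field $\p/\p y_a$ is denoted by $Z_a$, while $D,X_j,\cT,B$ are the same vector fields as before. Thus
\[
\nabla=(Z_1,Z_2,0)+N\p_3,\qquad \p_3=h^{-1}\p/\p y_3 .
\]
The class $\cA$ is stable under $\cT,Z_a,\delta\nabla$, and $\cA^1=\{f\in\cA:\nabla f\in\cA\}$ is stable under $\cT,Z_a$. The density and the Cartesian coefficients of $\cT$ and $Z_a$ lie in $\cA^1$.

\subsection{The Displacement Formulation}
Let $(\hat\rho,\hat F)$ solve the linear transport equations
\begin{equation}\label{hat}
D\hat\rho+\hat\rho\dv v=0,\qquad D\hat F_j=\hat X_jv,\qquad\text{where }\hat X_j=\hat F_j\cdot\nabla .
\end{equation}
Given a small displacement $\xi(t,x)$, put $\Psi=x+\xi$, $J=\det\nabla\Psi$ and $\nabla^\Psi=(\nabla\Psi)^{-\top}\nabla$. Define $\tilde U$ by
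\begin{equation}\label{ans}
\tilde\rho\circ\Psi=\hat\rho/J,\qquad \tilde v\circ\Psi=v+D\xi,\qquad \tilde F_j\circ\Psi=\hat F_j+\hat X_j\xi .
\end{equation}
The map $\Psi$ carries $D$, $\hat X_j$ and $\hat\rho\,dx$ to the corresponding objects for $\tilde U$. Hence $\tilde U$ satisfies the first and third lines of \eqref{sys}, provided the constraint holds initially. The momentum equation becomes
\begin{equation}\label{F}
\mathcal F(\xi;\hat\rho,\hat F):=D(v+D\xi)-\hat X_j(\hat F_j+\hat X_j\xi)+\nabla^\Psi H(\hat\rho/J)-\ve J\hat\rho^{-1}\cL^\Psi(v+D\xi)=0 .
\end{equation}
We have $\mathcal F(0;\rho,F)=R^a$. Write $\cL=\cL_{ij}\p_i\p_j$ and $K=-\ve\rho^{-1}\cL$. The derivative of $\mathcal F$ with respect to $\xi$ at $(0;\rho,F)$ is
\begin{equation}\label{P}
\begin{split}
P\xi={}&(D^2-X_jX_j)\xi-\nabla(c^2\dv\xi)-(\p_i\xi\cdot\nabla H)e_i+KD\xi\\
&+(\dv\xi)Kv+\ve\rho^{-1}\cL_{ij}\big\{\p_i\xi\cdot\nabla\p_jv+\p_i(\p_j\xi\cdot\nabla v)\big\}.
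\end{split}
\end{equation}

\subsection{Reduction of the System}
Define
\[
u=\cT\xi+(\cT N\cdot\xi)e_3,\qquad q=-c^2\dv\xi-\xi_aZ_aH .
\]
With $Z=(Z_1,Z_2)$, the quantities that we shall control are
\[
\be=(\xi,\,u,\,Z\xi,\,\dv\xi,\,\delta\nabla\xi,\,\delta^2\nabla^2\xi),\qquad \bd=\delta\nabla(u,\,Z\xi,\,\dv\xi).
\]
The derivative $\p_3\xi'$ appears only with a factor $\delta$. Below, $O(\cdot)$ denotes a linear combination of the components of its arguments with coefficients in $\cA$.

\begin{lemma}\label{red}
The following identities hold:
\begin{gather}
P\xi=\cT u+2Bu-Z_a(g_{ab}Z_b\xi)+\nabla q+Ku+KB\xi+O(\be,\bd),\label{r1}\\
Z_au=\cT Z_a\xi+O(\be),\qquad \dv u=\cT\dv\xi+O(\be),\label{r2}\\
\cT K\xi=Ku+O(\be),\qquad [Z_a,K]\xi=O(\be),\qquad [B,K]\xi=O(\be,\bd).\label{r3}
\end{gather}
\end{lemma}

\begin{proof}
Since $N\cdot\p_3\xi=\dv\xi-Z_a\xi_a$ and $\p_a=Z_a+N_a\p_3$, we have $N\cdot\p_i\xi=O(Z\xi,\dv\xi)$. For any function $f$,
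\begin{equation}\label{null}
\p_i\xi\cdot\nabla f=\p_i\xi_a\,Z_af+(N\cdot\p_i\xi)\,\p_3f .
\end{equation}
Hence $\delta\,\p_i\xi\cdot\nabla f=O(\delta\nabla\xi,Z\xi,\dv\xi)$ for $f\in\cA$. Taking $f=\delta\p_jv$ and $f=v$, and noting that $Kv\in\cA$, we see that the second line of \eqref{P} is $O(\be,\bd)$. Taking $f=H\in\cA^1$ in \eqref{null} gives
\[
\p_i\xi\cdot\nabla H=\p_i(\xi_aZ_aH)+O(\be).
\]
Now \eqref{r1} follows from \eqref{box}, because $\cT\xi=u+O(\xi)$ and each of $\cT,B,K$ maps $O(\xi)$ to $O(\be)$.

The first identity in \eqref{r2} follows from $[Z_a,\cT]=(Z_aw)\cdot Z$. For the second, put $\zeta=N\cdot\xi$. The definition of $u$ means that $u_a=\cT\xi_a$ and $N\cdot u=\cT\zeta$. Thus
\[
\dv\xi=Z_a\xi_a+\p_3\zeta-\p_3N\cdot\xi,\qquad \dv u=Z_a\cT\xi_a+\p_3\cT\zeta-\p_3N\cdot u .
\]
It remains to note that $\p_3N\in\cA$, that $\p_3\zeta=O(\be)$, and that $[\p_3,\cT]=\p_3w\cdot Z+h^{-1}(\cT h)\p_3$.

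A vector field with Cartesian coefficients in $\cA^1$ commutes with $\delta^2\nabla^2$ up to $O(\delta^2\nabla^2,\delta\nabla)$. This gives the first two identities in \eqref{r3}. The third follows from $[f,K]Z_a\xi=O(Z\xi,\delta\nabla Z\xi)$ for $f\in\cA$.
\end{proof}

\subsection{The Uniform Energy Estimate}

\begin{theorem}\label{energy}
There is $C$, independent of $\ve$, such that for all $\xi\in H^\infty((0,T)\times\R^3)$,
\[
\sup_{0\le t\le T}\|\be\|_{L^2}^2+\int_0^T\|\bd\|_{L^2}^2\,dt\le C\Big(\|\be(0)\|_{L^2}^2+\int_0^T\|P\xi\|_{L^2}^2\,dt\Big).
\]
\end{theorem}

\begin{proof}
Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\rho\,dx)$, in which $K$ is symmetric and nonnegative. Since $\rho\,dx=m\,dy$ with $m\in\cA$, the operators $Z_a$ and $B$ are skew-symmetric up to bounded operators. Similarly,
\[
\frac d{dt}\langle f_1,f_2\rangle=\langle\cT f_1,f_2\rangle+\langle f_1,\cT f_2\rangle+\langle O(f_1),f_2\rangle .
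\]
We write $\simeq$ for equality up to terms bounded by $C\|\be\|(\|\be\|+\|\bd\|)$.

\smallskip
\emph{Step 1: the multiplier $u$.} Since $\nabla\rho$ is bounded, \eqref{r2} gives
\[
\langle\nabla q,u\rangle\simeq-\langle q,\cT\dv\xi\rangle\simeq\frac12\frac d{dt}\|q/c\|^2 .
\]
Also $\langle Bu,u\rangle\simeq0$, and $-\langle Z_a(g_{ab}Z_b\xi),u\rangle\simeq\langle g_{ab}Z_b\xi,\cT Z_a\xi\rangle$. By \eqref{r1},
\begin{equation}\label{m1}
\langle P\xi,u\rangle\simeq\frac12\frac d{dt}\Big(\|u\|^2+\langle g_{ab}Z_a\xi,Z_b\xi\rangle+\|q/c\|^2\Big)+\langle Ku,u\rangle+\langle KB\xi,u\rangle .
\end{equation}
The last term has the size of $\|\bd\|^2$ and has no sign.

\smallskip
\emph{Step 2: the multiplier $K\xi$.} Note that $K\xi=O(\be)$. By \eqref{r3},
\begin{align*}
\langle\cT u,K\xi\rangle&\simeq\frac d{dt}\langle u,K\xi\rangle-\langle Ku,u\rangle,\\
\langle2Bu,K\xi\rangle&\simeq-2\langle u,KB\xi\rangle,\\
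\langle Ku+KB\xi,K\xi\rangle&\simeq\langle(\cT+B)K\xi,K\xi\rangle\simeq\frac12\frac d{dt}\|K\xi\|^2 .
\end{align*}
Since $\delta\nabla g$ is bounded,
\[
-\langle Z_a(g_{ab}Z_b\xi),K\xi\rangle\simeq\langle g_{ab}Z_b\xi,KZ_a\xi\rangle\simeq\mathcal D_1,
\]
where
\[
\mathcal D_1=\ve\int g_{ab}\big(\mu\nabla Z_a\xi:\nabla Z_b\xi+\nu\dv Z_a\xi\,\dv Z_b\xi\big)\,dx .
\]
Finally, $\dv\cL\xi=(\mu+\nu)\Delta\dv\xi$ and $\delta\nabla q=-c^2\delta\nabla\dv\xi+O(\be)$. Hence
\[
\langle\nabla q,K\xi\rangle=-\ve(\mu+\nu)\int\nabla q\cdot\nabla\dv\xi\,dx\simeq\mathcal D_2:=\ve(\mu+\nu)\int c^2|\nabla\dv\xi|^2dx .
\]
Adding these identities gives
\begin{equation}\label{m2}
\langle P\xi,K\xi\rangle\simeq\frac d{dt}\Big(\langle u,K\xi\rangle+\frac12\|K\xi\|^2\Big)-\langle Ku,u\rangle-2\langle KB\xi,u\rangle+\mathcal D_1+\mathcal D_2 .
\end{equation}

\smallskip
\emph{Step 3: cancellation.} Add half of \eqref{m2} to \eqref{m1}. The terms $\langle KB\xi,u\rangle$ cancel. Since $\frac d{dt}\|\xi\|^2\simeq0$, we obtain
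\[
\frac{d\mathcal E}{dt}+\langle Ku,u\rangle+\mathcal D_1+\mathcal D_2\simeq2\big\langle P\xi,u+\tfrac12K\xi\big\rangle,
\]
where
\[
\mathcal E=\big\|u+\tfrac12K\xi\big\|^2+\tfrac14\|K\xi\|^2+\langle g_{ab}Z_a\xi,Z_b\xi\rangle+\|q/c\|^2+\|\xi\|^2 .
\]
The matrix $g$ is uniformly positive and $\cL$ is elliptic. By interpolation for $\delta\nabla\xi$, the energy $\mathcal E$ is therefore comparable to $\|\be\|^2$. Likewise, $\langle Ku,u\rangle+\mathcal D_1+\mathcal D_2$ is comparable to $\|\bd\|^2$. Young's and Gronwall's inequalities finish the proof.
\end{proof}

\subsection{Higher-Order Estimates}
For higher derivatives we can afford powers of $\ve^{-1}$. From now on $M\ge1$ denotes exponents that depend on $s$ but \emph{not on the order $k$} of the approximation. Constants depending on $k$ are absorbed by taking $\ve$ small. This is possible because $n$ Cartesian derivatives of any element of $\cA$ are $O(\delta^{-n})$. Put
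\[
\|\xi\|_{\cX^s}=\|\xi\|_{C([0,T];H^{s+1})}+\|D\xi\|_{C([0,T];H^s)}+\|D\xi\|_{L^2(0,T;H^{s+1})}.
\]

\begin{proposition}\label{high}
For $s\ge1$, the problem $P\xi=f$, $\xi(0)=0$, $D\xi(0)=v_*$ has a unique solution in $\cX^s$, and
\[
\|\xi\|_{\cX^s}\le\ve^{-M}\big(\|f\|_{L^2H^{s-1}}+\|v_*\|_{H^s}\big).
\]
\end{proposition}

\begin{proof}
Write $P=D^2+KD+P_2$, where $P_2$ is a second-order operator in $x$. For fixed $\ve$, this is a parabolic system for $D\xi$ coupled to a transport equation for $\xi$. It is uniquely solved by iteration on short time intervals. By density, it suffices to prove the estimate for data in $H^\infty$.

Let $s=1$. Theorem \ref{energy} bounds $\xi$ in $L^\infty H^2$ and $D\xi$ in $L^\infty L^2\cap L^2H^1$. Hence it bounds in $L^2L^2$ the right side of
\[
\rho\,\p_tD\xi-\ve\cL D\xi=\rho\,(f-P_2\xi-v\cdot\nabla D\xi).
\]
Multiplying by $\p_tD\xi$ and using the ellipticity of $\cL$ gives the estimate.

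For the induction, let $\Xi(t,\cdot)$ be the inverse of the flow map of $v$. It equals $\mathbf Y(0)^{-1}\circ\mathbf Y(t)$, where $\mathbf Y=(Y,y_3)$ has Jacobian $h^{-1}\det\nabla'Y$. This Jacobian is bounded above and below. So all derivatives of $\nabla\Xi$ and $(\nabla\Xi)^{-1}$ are bounded by powers of $\ve^{-1}$ independent of $k$.

The vector fields $V_i=\p/\p\Xi_i$ commute with $D$. Therefore
\[
PV_i\xi=V_if+[K,V_i]D\xi+[P_2,V_i]\xi,\qquad V_i\xi(0)=0,\quad DV_i\xi(0)=\p_iv_* .
\]
Both commutators have order two, so the last two terms of the source are bounded in $L^2H^{s-1}$ by $\ve^{-M}\|\xi\|_{\cX^s}$. Apply the estimate at level $s$ to $\xi$ and to $V_i\xi$. Since $\|\xi\|_{\cX^{s+1}}\le\ve^{-M}(\|\xi\|_{\cX^s}+\sum_i\|V_i\xi\|_{\cX^s})$, the estimate at level $s+1$ follows.
\end{proof}

\section{Nonlinear Iteration and Proof of Theorem \ref{T2}}\label{s6}

Let $s\ge3$, let $\tilde U_0$ satisfy the constraint, and put $d=\|\tilde U_0-U^a(0)\|_{H^s}$. Solve \eqref{hat} with the data $(\tilde\rho_0,\tilde F_0)$. Explicitly,
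\[
\hat\rho=(\tilde\rho_0\circ\Xi)\det\nabla\Xi,\qquad \hat F=(\nabla\Xi)^{-1}\tilde F_0\circ\Xi ,
\]
so that $\|(\hat\rho-\rho^a,\hat F-F^a)\|_{CH^s}\le\ve^{-M}d$. The Cauchy problem for \eqref{F} is
\begin{equation}\label{fix}
P\xi=-R^a-\mathcal Q(\xi),\qquad \xi(0)=0,\quad D\xi(0)=\tilde v_0-v^a(0),
\end{equation}
where $\mathcal Q(\xi)=\mathcal F(\xi;\hat\rho,\hat F)-R^a-P\xi$.

The term $D^2\xi$ cancels in $\mathcal Q$. What remains is a smooth function of $(\hat\rho,\hat F,\nabla\xi)$ and their first derivatives, and it is affine in $(\nabla D\xi,\nabla^2D\xi)$. Since $H^{s-1}$ is an algebra, for small arguments we have $\|\mathcal Q(0)\|_{L^2H^{s-1}}\le\ve^{-M}d$ and
\[
\|\mathcal Q(\xi)-\mathcal Q(\tilde\xi)\|_{L^2H^{s-1}}\le\ve^{-M}\big(d+\|\xi\|_{\cX^s}+\|\tilde\xi\|_{\cX^s}\big)\|\xi-\tilde\xi\|_{\cX^s}.
\]
Moreover, $\mathcal Q$ is Lipschitz in $\tilde U_0\in H^s$ with constant $\ve^{-M}$.

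Fix $M$ for which these bounds and Proposition \ref{high} hold. Put $r=\|R^a\|_{L^2H^{s-1}}\le C\delta^{k-s}$. If $d+r\le\ve^{6M}$, then \eqref{fix} defines a contraction on the ball of radius $\ve^{3M}$ in $\cX^s$. Its fixed point satisfies $\|\xi\|_{\cX^s}\le C\ve^{-2M}(d+r)$, and it is Lipschitz in $\tilde U_0$ with constant $C\ve^{-2M}$.

Formula \eqref{ans} now gives a solution $\tilde U$ of \eqref{sys} on $[0,T]$ with data $\tilde U_0$. For fixed $\ve$, solutions of this regularity are unique by the usual $L^2$ estimate. Write
\[
\tilde U-U^a=(\tilde U\circ\Psi-U^a\circ\Psi)\circ\Psi^{-1}.
\]
The map $(f,\xi)\mapsto f\circ(x+\xi)^{-1}$ is continuous from a small ball of $H^s\times H^{s+1}$ to $H^s$, with values bounded by $C\|f\|_{H^s}$, and it is Lipschitz into $H^{s-1}$. Hence, for some $M_1=M_1(s)$,
\[
\|\tilde U-U^a\|_{CH^s}\le\ve^{-M_1}(d+r),
\]
and $\tilde U_0\mapsto\tilde U$ is Lipschitz from $H^s$ to $CH^{s-1}$ with constant $\ve^{-M_1}$.

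Choose $k$ so large that $r\le\ve^{6M+M_1+1}$, and let $U^\ve$ be the solution with data $U^a(0)$. This proves (iii), and it gives $\|U^\ve-U^a\|_{L^\infty}\le C\ve$. Lemma \ref{symb}(i) then gives (ii), with $\varphi^\ve=\varphi^a$.

For (i), let $y_3$ and $\tilde y_3$ be the coordinates of a point $x$ with respect to $\varphi^a$ and $\varphi^\pm$. Then $|y_3-\tilde y_3|\le C\delta$, and $|\tilde y_3|$ is comparable to $\operatorname{dist}(x,\Gamma(t))$. If $|\tilde y_3|\ge2C\delta$, the bound for $U^\ve-U$ follows from (ii) and the rapid convergence of $U^\inn$ as $z\to\pm\infty$. Otherwise it follows from boundedness. The density has no layer term in (ii) and is Lipschitz, so $|\rho^\ve-\rho|\le C\delta$ everywhere. In the planar case we take $U^a=\bar U^\ve$.\qed

\section{Instability for Disjoint Cones}\label{s7}

In the variables $x/\delta=(\tilde x',z)$, and after a Fourier transform in $\tilde x'$, the linearization of \eqref{sys} at $\bar U^\ve$ is
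\begin{equation}\label{lin}
\delta\p_t\dot U=\mathsf L(t,\bk)\dot U+\delta\,\mathsf L_1(t,\bk)\dot U .
\end{equation}
The viscous part $\mathsf L_1$ has order two and appears only in the velocity equation. Put $\alpha=\lambda+i\bk\cdot\bar v'$, $q=c^2\dot\rho/\bar\rho$ and $\nabla=(i\bk,\p_z)$. The equation $\mathsf L\dot U=\lambda\dot U$ reads
\begin{equation}\label{eig}
\begin{aligned}
\alpha q+c^2\dv\dot v&=0,\\
\alpha\dot v+\dot v_3\p_z\bar v+\nabla q&=i(\bk\cdot\bar F_j')\dot F_j+\dot F_{3j}\p_z\bar F_j,\\
\alpha\dot F_j+\dot v_3\p_z\bar F_j&=i(\bk\cdot\bar F_j')\dot v+\dot F_{3j}\p_z\bar v .
\end{aligned}
\end{equation}

\subsection{Growing Modes}
The mechanism in Step 4 below is known in plasma physics as the resonant flow instability; see Tirry--\v Cade\v z--Erd\'elyi--Goossens \cite{TCEG}.

\begin{lemma}\label{mode}
Under the assumptions of Theorem \ref{T3}, there is $\bk_0\ne0$ such that $\mathsf L(0,\bk_0)$ has an eigenvalue $\lambda_0$ with $\operatorname{Re}\lambda_0>0$ that is isolated and algebraically simple in every $H^n(\R)$.
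\end{lemma}

\begin{proof}
\emph{Step 1: reduction to an ODE.} Write $\bk=k\eta$ with $|\eta|=1$ and $k>0$, and write $\lambda=-ik\omega$ with $\operatorname{Im}\omega>0$. Set
\[
u(z)=\bar v'(0,z)\cdot\eta,\qquad f(z)=|\bar F'(z)^\top\eta|,\qquad \sigma=(u-\omega)^2-f^2 .
\]
Then $\alpha$ and $\sigma$ are bounded away from zero. Define $\xi$ by $\dot v=\alpha\xi-\xi_3\p_z\bar v$. Equations \eqref{eig} give $\dot F_j=i(\bk\cdot\bar F_j')\xi-\xi_3\p_z\bar F_j$, $q=-c^2\dv\xi$ and $\nabla q=k^2\sigma\xi$. With $\zeta=k\xi_3$, they are equivalent to
\begin{equation}\label{ode}
\p_zq=k\sigma\zeta,\qquad \p_z\zeta=k(\sigma^{-1}-c^{-2})q .
\end{equation}
At $z=\pm\infty$ there is one decaying solution, which behaves like $e^{\mp k\gamma_\pm z}$. Here $\gamma_\pm=(1-\sigma_\pm/c^2)^{1/2}$ has positive real part.

The same algebraic elimination reduces the resolvent equation to \eqref{ode} with a source. Its Green function is a holomorphic, exponentially decaying kernel divided by the Wronskian of the two decaying solutions. At a simple zero of the Wronskian, the resolvent on $H^n$ therefore has a simple pole with residue of rank one. It suffices to find such a zero.

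\smallskip
\emph{Step 2: long waves.} The ratio $r=\zeta/q$ solves $\p_zr=k(\sigma^{-1}-c^{-2}-\sigma r^2)$. The decaying solutions correspond to the solutions $r_\pm$ with limits $r_\pm^\infty=\mp\gamma_\pm/\sigma_\pm$. Fix a real $z_0$. For small $k$, a contraction in the norm $\sup e^{2|z|/L}|r_\pm-r_\pm^\infty|$ constructs $r_\pm$ on $\pm(z-z_0)\ge0$, holomorphically in $\omega$. Up to a nonvanishing factor, the Wronskian is
\begin{equation}\label{ev}
r_-(z_0)-r_+(z_0)=\Delta(\omega)+k\,\mathcal I(\omega)+O(k^2),
\end{equation}
where
\[
\Delta=\frac{\gamma_+}{\sigma_+}+\frac{\gamma_-}{\sigma_-}=\frac{c^2(\gamma_++\gamma_-)(1-\gamma_+\gamma_-)}{\sigma_+\sigma_-},\qquad
\mathcal I=\sum_\pm\int_{\pm(z-z_0)>0}\Big(\frac1\sigma-\frac1{c^2}-\sigma(r_\pm^\infty)^2\Big)dz .
\]
The function $\Delta$ is the dispersion function of the inviscid sheet.

\smallskip
\emph{Step 3: choice of $\eta$.} Let $\Lambda(\omega)=(c^2-\sigma_+)(c^2-\sigma_-)=c^4\gamma_+^2\gamma_-^2$. Consider the real intervals
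\[
I_\pm=\{\sigma_\pm\le0\}=[u_\pm-f_\pm,u_\pm+f_\pm],\qquad I_0=\{\sigma_+<c^2,\ \sigma_-<c^2\}.
\]
The polynomial $\Lambda$ is a monic quartic with four real zeros. If $I_0\ne\emptyset$, it is the interval between the middle two, and $\log\Lambda$ is strictly concave there. Then $\Lambda_*=\max_{I_0}\Lambda$ depends analytically on $\eta$. The equation $\Lambda=c^4$ has exactly two real roots outside $I_0$, both simple. Its other two roots are simple and nonreal if $\Lambda_*<c^4$. They are simple roots $\omega_1<\omega_2$ in $I_0$ if $\Lambda_*>c^4$.

The function $[u]-f_+-f_-$ is concave and homogeneous in $\eta$. By assumption it is positive somewhere. So it is positive on an open arc of the unit circle and negative outside the closure of this arc. At an endpoint of the arc the intervals $I_\pm$ touch, and $I_0\neq\emptyset$ nearby. Just outside the arc their interiors overlap, so that $\Lambda_*>c^4$. By analyticity, we can choose $\eta$ inside the arc with $I_0\ne\emptyset$ and $\Lambda_*\ne c^4$. For this $\eta$, the interval $I_+$ lies strictly to the right of $I_-$.

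If $\Lambda_*<c^4$, take the root with positive imaginary part. Since $\operatorname{Re}\gamma_\pm>0$, we have $\gamma_+\gamma_-\ne-1$. The root is thus a simple zero of $\Delta$, and by \eqref{ev} it persists for small $k$.

\smallskip
\emph{Step 4: neutral roots.} Suppose that $\Lambda_*>c^4$. On $[\omega_1,\omega_2]$ we have $\Lambda\ge c^4$, so this interval is contained in $I_+\cup I_-$. It therefore lies in one of them, and by symmetry we may assume that it lies in $I_+$. Then $\sigma_+<0<\sigma_-$ at both roots. Hence $\omega_1,\omega_2$ are simple zeros of $\Delta$, at which $\p_\omega\Delta$ is real and has opposite signs.

For $\omega=\omega_l$, $l=1,2$, the function $\sigma$ is a convex quadratic polynomial in $\kappa\in[0,1]$ that changes sign. So it has exactly one real zero $z_l$, and this zero is simple. On $z\le z_l$ we have $(\omega_l-u)^2\ge f^2>0$. Since $\omega_l>u_-$, it follows that $\p_\omega\sigma=2(\omega_l-u)>0$ at $z_l$.

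The function $\sigma$ is analytic in $z$. As $\omega$ enters the upper half-plane, its zero leaves the real axis on a definite side. Take $z_0\ne z_l$ and indent the $z$-axis near $z_l$ on the other side. Step 2, carried out along this contour, continues \eqref{ev} holomorphically to a full neighborhood of $\omega_l$. Since $r_\pm^\infty$ are real at $\omega_l$, Plemelj's formula gives
\[
\operatorname{Im}\mathcal I(\omega_l)=-\pi/|\p_z\sigma(z_l,\omega_l)|<0,\qquad l=1,2 .
\]
For small $k$, \eqref{ev} has the simple zeros $\omega_l-k\,\mathcal I(\omega_l)/\p_\omega\Delta(\omega_l)+O(k^2)$. One of the two has positive imaginary part.
\end{proof}

\begin{remark}\label{gap}
If $\bar F^+(\bar F^+)^\top=\bar F^-(\bar F^-)^\top$, the maximum of $\Lambda$ is attained midway between $I_-$ and $I_+$. So $\Lambda_*<c^4$ in Step 3, and the inviscid sheet is itself unstable.

In contrast, let $\bar F'^\pm(\bar F'^\pm)^\top=f_\pm^2I$ with constants $f_+\ne f_-$, and let $|[\bar v]|=f_++f_-$. Then $\Lambda_*>c^4$ in every direction. Indeed, either the interiors of $I_\pm$ overlap, or the intervals touch at a point where $\Lambda=c^4$ and $|\p_\omega\Lambda|=2c^2|f_+-f_-|\neq0$. By compactness this persists for slightly larger $|[\bar v]|$. For such states $\Delta$ has no nonreal zero in any direction, and yet Theorem \ref{T3} applies.
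\end{remark}

\subsection{Proof of Theorem \ref{T3}}
The difference $\mathsf L(t,\bk)-\mathsf L(0,\bk_0)$ is a multiplication operator that depends smoothly on the parameters. By perturbation theory \cite{Ka}, the simple eigenvalue continues to a smooth $\lambda(t,\bk)$ near $(0,\bk_0)$, with smooth spectral projection and reduced resolvent. This holds simultaneously in any finite number of the spaces $H^n(\R)$. We shrink the neighborhood so that $\gamma_0\le\operatorname{Re}\lambda\le4\gamma_0$, where $\gamma_0=\frac12\operatorname{Re}\lambda_0$.

Given $n$, solve
\[
(\lambda-\mathsf L)U_0=0,\qquad(\lambda-\mathsf L)U_l=(\mathsf L_1-\p_t)U_{l-1}\quad(1\le l\le n),\qquad U_0\ne0 .
\]
The solvability condition for $U_l$ is a linear ODE in $t$ for the component of $U_{l-1}$ along the eigenvector, so it can be met.

The linearized constraint $\mathcal C_j\dot U=\dv(\bar\rho\dot F_j+\dot\rho\bar F_j)$ satisfies $\mathcal C_j\mathsf L=-i(\bk\cdot\bar v')\mathcal C_j$ and $\mathcal C_j\mathsf L_1=0$. Hence $\alpha\,\mathcal C_jU_0=0$ and $\alpha\,\mathcal C_jU_l=-\p_t\mathcal C_jU_{l-1}$. By induction, $\mathcal C_jU_l=0$ for all $l$.

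With a nonzero cutoff $\phi$ supported near $\bk_0$, put
\[
\dot U^a=\operatorname{Re}\int\phi(\bk)\exp\Big(i\bk\cdot\tilde x'+\frac1\delta\int_0^t\lambda\Big)\sum_{l=0}^n\delta^lU_l\,d\bk .
\]
Let $\dot U$ be the exact solution of \eqref{lin} with the same initial data. The standard symmetric energy estimate bounds the growth of solutions of \eqref{lin} in $L^2$ by $Ce^{C_0t/\delta}$, where $C_0\ge4\gamma_0$ is independent of $n$. By Plancherel's theorem, for small $t$ and in the rescaled variables,
\[
\|\dot U(0)\|_{H^s}\le C,\qquad \|\dot U^a(t)\|_{L^2}\ge C^{-1}e^{\gamma_0t/\delta},\qquad \|\dot U(t)-\dot U^a(t)\|_{L^2}\le C\delta^ne^{C_0t/\delta}.
\]
Take $A=(M+s+1)/\gamma_0$, and then $n\ge2C_0A$. Returning to the variable $x$ costs at most $\delta^{-s}$ in the ratio of the two norms. So, for small $\ve$,
\[
\|\dot U(t_\ve)\|_{L^2}\ge2\ve^{-M}\|\dot U(0)\|_{H^s}.
\]

Now fix $\ve$, and perturb the initial values of $(\rho,v,\rho F)$ by $\theta(\dot\rho,\dot v,\bar\rho\dot F+\dot\rho\bar F)|_{t=0}$. The constraint holds exactly. For fixed $\ve$ and small $\theta$, the usual $H^3$ energy estimate shows that the solution $\tilde U$ exists on $[0,t_\ve]$ and that $\tilde U-\bar U^\ve=O(\theta)$ in $H^3$. The $L^2$ estimate then gives $\tilde U-\bar U^\ve=\theta\dot U+O(\theta^2)$ in $L^2$. The theorem follows for all sufficiently small $\theta$.\qed

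\end{document}
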